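# Fault-Tolerant Stabilizer Circuits with Polylogarithmic Overhead

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that every stabilizer state with a Clifford circuit of size $s$ can be prepared by a circuit of size $s\,\mathrm{polylog}\,s$ and depth $\mathrm{polylog}\,s$ in which any $w$ faults, for any $w$, are either detected or leave an error on at most $w$ qubits. Further results include: the same bounds for Clifford isometries acting on unencoded inputs; fault-tolerant encoders of quasi-linear size for asymptotically good quantum codes; and, underlying these, quasi-linear normal realizations of sparsely defined linear codes that are sound together with their duals.

## 1 Introduction

Fault-tolerant state preparation goes back to Shor [1] and Steane [2]. A single fault in an ordinary encoding circuit can damage most of its outputs. One therefore asks for a circuit in which $w$ undetected faults do no more harm than $w$ errors on the output qubits. Rodatz, Poór and Kissinger [3] have formalized this requirement as *fault equivalence*.

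How much must it cost? Repeating measurements or concatenating small codes protects against $t$ faults at an overhead polynomial in $t$, and $t$ may be as large as the number $n$ of outputs. The recent general constructions for CSS states [4, 5] start from a generator matrix in systematic form and pay for each nonzero entry. For an asymptotically good classical code this gives size $\Omega(n^2)$, even when an unprotected circuit of size $O(n)$ exists. We know of no earlier general bound of the form $s^{1+o(1)}$, where $s$ is the unprotected size.

A case of particular interest was posed by Wills, Lin, Zhang and Hsieh [6, Open Problem 3]. Having constructed good quantum codes with linear-size encoders, they ask whether good codes can have *fault-tolerant* encoders of low depth and complexity. Golowich and Guruswami [7] give constant-overhead encoding of bare qubits for a particular code family, under stochastic noise. Worst-case faults are treated in [8, 9], where the goal is to protect a computation against a budget of errors per time step, rather than to bound the output error by the number of faults.

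In this paper we determine the cost of worst-case fault tolerance for every stabilizer state, up to polylogarithmic factors:

- (**Preparation**) A Clifford circuit of size $s$ can be replaced by one of size $s\,\mathrm{polylog}\,s$ and depth $\mathrm{polylog}\,s$ that is fault-tolerant against any number of faults.
- (**Encoding**) The same holds for Clifford isometries. In particular, good quantum codes have fault-tolerant encoders of size $n\,\mathrm{polylog}\,n$ and depth $\mathrm{polylog}\,n$. This answers the question of [6] for worst-case faults.

As in [3, 4], a circuit may reject when it detects a fault, and parities of measurement outcomes are computed without error. Rejection can be avoided at the price of a factor 2 in the error weight, but we do not give an efficient decoder for that version.

Our language is that of normal realizations of linear codes [10, 11]. These are essentially the phase-free ZX diagrams of [12]. Bit-flip faults act on a realization, and phase-flip faults act on its dual. We construct realizations by a recursion that commutes with duality, so that one soundness proof handles both. Square-root recursion on Reed–Solomon codes is familiar from the proofs of proximity of Ben-Sasson and Sudan [13], where only the primal side is needed. Products of such codes are also used in [8].

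In Section 2, we define the fault model and record two standard tools. In Section 3, we define robust realizations. Section 4 proves a lemma on polynomials over a grid. Section 5 introduces a class of descriptions that is closed under the recursion, and Section 6 carries out the recursion. In Section 7, we turn robust realizations into circuits.

## 2 Circuits and faults

### 2.1 Definitions

A *Clifford description* of an $n$-qubit state $\psi$ is a circuit of Hadamard, phase and CNOT gates, applied to qubits in state $|0\rangle$, that yields a nonzero multiple of $\psi$ when all but $n$ qubits are projected onto $\langle 0|$. Its *size* is the number of gates plus the number of qubits. Any ordinary Clifford circuit for $\psi$ is such a description.

A *protocol* is built from preparations of $|0\rangle$, one- and two-qubit Clifford gates on arbitrary qubits, single-qubit Pauli measurements, and single-qubit Pauli gates controlled by affine functions of earlier outcomes. It *accepts* if certain affine functions of the outcomes vanish. Ancillas may be discarded. The *size* of a protocol counts all quantum operations, including idle steps. The classical parity computations are not counted in the size or depth.

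A *fault* is a flipped measurement outcome, or an arbitrary Pauli operator on the qubits of one operation or idle step. We write $\mathsf X,\mathsf Y,\mathsf Z$ for the Pauli matrices, and we ignore nonzero scalar factors in states.

A protocol prepares $\psi$ *fault-tolerantly* if:

- without faults, it always accepts;
- for every $w\ge0$, whenever it accepts in the presence of $w$ faults, its output is $E\psi$ for a Pauli operator $E$ of weight at most $w$.

### 2.2 Two standard tools

The first tool replaces projections by measurements.

**Lemma (measurement).** Let some qubits of a stabilizer state $\Omega$ be measured in the joint eigenbasis of a maximal commuting group of Pauli operators on those qubits. Suppose that $\langle o_0|\Omega\rangle=\psi\neq0$ for one outcome $o_0$. Then there are an affine acceptance test and an affinely controlled Pauli correction such that:

(a) measuring $\Omega$ always leads to acceptance;

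(b) for every Pauli operator $E$, measuring $E\Omega$ leads, upon acceptance, to the state $\langle o_0|E\Omega\rangle$, which is then nonzero;

(c) $\langle o_0|E\Omega\rangle$ is always either zero or a Pauli image of $\psi$.

*Proof:* By the stabilizer formalism [14], the possible outcomes for $\Omega$ form an affine space. They are the vectors $\langle o|=\langle o_0|g'$, where $g'\otimes g''$ runs through the stabilizer of $\Omega$ and $g'$ acts on the measured qubits. Accept exactly these outcomes, and choose $g'\otimes g''$ as an affine function of $o$. Pauli operators commute up to sign, so $\langle o|E\Omega\rangle=g''\langle o_0|E\Omega\rangle$ up to a phase. Applying $g''$ gives (b). For (c), the part of $E$ on the measured qubits merely changes $o_0$ into another outcome. ∎

The second tool is Shor's method [1], which is affordable for small states.

**Lemma (small states).** Every stabilizer state on $d$ qubits has a fault-tolerant protocol of size and depth $d^{O(1)}$.

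*Proof:* We first prepare a cat state $|0^d\rangle+|1^d\rangle$. Start from $|+\rangle^{\otimes d}$. In each of $d$ rounds, measure every $\mathsf Z_1\mathsf Z_j$, $j\ge2$, using a fresh ancilla and two CNOT gates. Reject unless all rounds agree, and apply the $\mathsf X$ corrections indicated by the outcomes.

With $w<d$ faults, some round is fault-free. Each later fault flips at most one cat qubit, since the cat qubits are only controls. The result is a cat state with at most $w$ $\mathsf X$ errors and arbitrary $\mathsf Z$ errors.

Now take $d$ data qubits. In each of $d$ rounds, measure all $d$ stabilizer generators of the target. To measure $g=g_1\otimes\cdots\otimes g_d$, prepare a new cat state, apply $g_j$ to data qubit $j$ controlled by cat qubit $j$, and measure the cat qubits in the $\mathsf X$ basis. Reject unless all rounds agree, and apply a Pauli operator that corrects the reported signs.

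With $w<d$ faults, some round is fault-free, and it leaves the data in the eigenstate with the reported signs. In later rounds, an $\mathsf X$ error on cat qubit $j$ applies $g_j$ to the data. Existing data errors and $\mathsf Z$ errors on the cat only change outcomes. Thus each later fault adds at most one data error.

Finally, Pauli faults and outcomes affect only the signs in the stabilizer group. The output is therefore always a Pauli image of the target, which settles the case $w\ge d$. ∎

## 3 Robust realizations

Throughout, $\mathbb F$ is a finite field of characteristic 2.

### 3.1 Realizations and their duals

A *normal realization* $\mathcal R$ is a graph in which each vertex $v$ has a set of half-edges and a linear code $C_v$ over $\mathbb F$ whose coordinates are those half-edges. Some half-edges are paired into edges, and the others are *external*.

A *configuration* is a choice of one codeword at every vertex. An edge is *broken* if its two halves have different values. The code *realized* by $\mathcal R$ consists of the external parts of the configurations with no broken edge.

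The *dual realization* $\mathcal R^\circ$ is obtained by replacing each $C_v$ by $C_v^\perp$. We will use Forney's duality theorem [10]: if $\mathcal R$ realizes $C$, then $\mathcal R^\circ$ realizes $C^\perp$. In characteristic 2, no sign changes are needed.

We will also use the identity behind the proof of this theorem in [11]. Let $\mathcal U=\prod_vC_v$, and let $\mathcal V$ be the space of all assignments to half-edges that agree on the two halves of every edge. Then

$$(\mathcal U\cap\mathcal V)^\perp=\mathcal U^\perp+\mathcal V^\perp. \tag{1}$$

Here $\mathcal U^\perp$ is the space of configurations of $\mathcal R^\circ$, and $\mathcal V^\perp$ consists of the elements of $\mathcal V$ with zero external part.

### 3.2 Soundness and robustness

We say that $\mathcal R$ is *sound* for a code $C$ if, for every $w$, the external part of every configuration with $w$ broken edges is within Hamming distance $w$ of $C$. We call $\mathcal R$ a *robust realization* of $C$ if $\mathcal R$ is sound for $C$ and $\mathcal R^\circ$ is sound for $C^\perp$.

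Taking $w=0$, we see that a robust realization realizes a subcode of $C$ whose dual is contained in $C^\perp$. It therefore realizes exactly $C$. Consequently, we will never need to check that the codewords of $C$ extend to configurations.

**Example.** A single vertex with code $C$ is a robust realization of $C$. A path of equality constraints realizes a repetition code, but is not sound when it is long, since one broken edge can flip half of the symbols.

**Lemma (substitution).**

(a) If each vertex of a robust realization of $C$ is replaced by a robust realization of its code, then the result is a robust realization of $C$.

(b) A robust realization of $C\times\{0\}^j$ becomes a robust realization of $C$ when the last $j$ external half-edges are deleted and the vertex codes are punctured accordingly.

*Proof:* (a) Consider a configuration with $w_0$ broken edges of the outer graph and $w_v$ broken edges inside the replacement for $v$. By changing at most $w_v$ values on the half-edges of $v$, we obtain a word of $C_v$. Each change either alters one external symbol or breaks at most one more outer edge. Soundness of the outer realization now bounds the distance to $C$ by $w_0+\sum_vw_v$. Substitution commutes with duality, so the same argument applies to the dual.

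(b) A configuration of the punctured realization extends to one of the original realization, with the same broken edges. A configuration of its dual extends by zeroes. Apply soundness for $C\times\{0\}^j$ and for $C^\perp\times\mathbb F^j$, respectively. ∎

## 4 Polynomials on a grid

We will compare arrays whose rows are polynomials with arrays whose columns are polynomials. The classical result of Polishchuk and Spielman [15] requires the two rates to sum to less than one. This cannot hold both for a pair of codes and for their duals.

The restriction can be removed for special evaluation sets, as has been shown in recent work on quantum locally testable codes [16, 17, 18]. We need a variant for arbitrary subsets of two subfields, and give a short proof. It combines the error locator of [15] with a Galois twist of the kind used by Beukers and Smyth [19].

From now on, $\mathbb F$ has degree $\ell=a(a+1)$ over $\mathbb F_2$. Let $K_1$ and $K_2$ be its subfields of orders $2^a$ and $2^{a+1}$. Since $a^2\equiv0\pmod a$ and $a^2\equiv1\pmod{a+1}$, the automorphism $\sigma(z)=z^{2^{a^2}}$ is the identity on $K_1$ and is squaring on $K_2$.

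For $\Psi\in\mathbb F[X,Y]$, define $\Psi^*(X,Y)=\Psi^\sigma(X,Y^2)$, where $\sigma$ is applied to the coefficients. On $K_1\times K_2$ we have $\Psi^*(\alpha,\beta)=\sigma(\Psi(\alpha,\beta))$, so $\Psi$ and $\Psi^*$ have the same zeroes there.

**Lemma (twist).** If $\Psi$ is irreducible and involves both variables, then $\Psi$ does not divide $\Psi^*$.

*Proof:* Suppose that $\Psi^*=h\Psi$. Comparing degrees in $X$ gives $h\in\mathbb F[Y]$. The coefficients $c_i(Y)$ of the powers of $X$ in $\Psi$ generate the unit ideal, and hence so do the polynomials $c_i^\sigma(Y^2)$. Since $h$ divides all of the latter, it is constant. But the degree of $\Psi^*$ in $Y$ is twice that of $\Psi$, which is positive. ∎

**Lemma (grid).** Let $I'\subseteq K_1$ and $J'\subseteq K_2$ have size $7k$. Let $f_\beta(X)$, $\beta\in J'$, and $g_\alpha(Y)$, $\alpha\in I'$, be polynomials over $\mathbb F$ of degree less than $4k$. Suppose that $f_\beta(\alpha)\ne g_\alpha(\beta)$ for at most $k^2$ pairs $(\alpha,\beta)$. Then there is a polynomial $P$, of degree less than $4k$ in each variable, such that

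- $P(X,\beta)=f_\beta(X)$ for all but at most $k$ values $\beta\in J'$;
- $P(\alpha,Y)=g_\alpha(Y)$ for all but at most $k$ values $\alpha\in I'$.

*Proof:* Let $Z$ be the set of disagreements. Suppose that $\Lambda$ vanishes on $Z$ and has degree at most $d\le2k$ in each variable. The array $\Lambda(\alpha,\beta)f_\beta(\alpha)=\Lambda(\alpha,\beta)g_\alpha(\beta)$ has rows and columns of degree less than $4k+d$. It is therefore given by a polynomial $R_\Lambda$ of degree less than $4k+d$ in each variable.

Since $(k+1)^2>|Z|$, we may fix a nonzero such $\Lambda$ with $d=k$. Write $R_\Lambda/\Lambda=P/D$ in lowest terms. Then $D$ divides $\Lambda$, and $P$ has degree less than $5k$ in each variable.

Let $\Lambda'$ be any polynomial that vanishes on $Z$ and has degree at most $2k$ in each variable. The polynomials $R_\Lambda\Lambda'$ and $R_{\Lambda'}\Lambda$ agree on the grid and have degree less than $7k$ in each variable, so they are equal. Hence $P\Lambda'=R_{\Lambda'}D$, and so $D$ divides $\Lambda'$.

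Suppose that $D$ has an irreducible factor $\Psi$ involving both variables. Write $\Lambda=\Psi^e\Lambda_1$ with $\Psi\nmid\Lambda_1$, and take $\Lambda'=\Psi^*\Lambda_1$. This polynomial vanishes on $Z$ and has degree at most $2k$ in each variable. By the twist lemma it is not divisible by $\Psi$, a contradiction. Therefore $D=D_1(X)D_2(Y)$.

For all but at most $k$ values $\beta\in J'$, the polynomial $\Lambda(X,\beta)$ is nonzero. We have $R_\Lambda(X,\beta)=\Lambda(X,\beta)f_\beta(X)$, so for these values

$$P(X,\beta)=D_1(X)D_2(\beta)f_\beta(X). \tag{2}$$

The remainder of $P$ modulo $D_1(X)$ has degree less than $5k$ in $Y$ and vanishes at $6k$ or more values of $Y$. Thus $D_1$ divides $P$, and must be constant. By symmetry $D_2$ is constant, so we may take $D=1$.

Now (2) is the assertion about rows. It also shows that for $j\ge4k$ the coefficient of $X^j$ in $P$ has at least $6k$ roots, and so vanishes. The argument for columns is the same. ∎

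## 5 Toeplitz descriptions

In this section, we introduce a class of descriptions that covers both sparse linear systems and Reed–Solomon codes. These descriptions need not be sound. Let $\gamma$ and $\eta$ generate the multiplicative groups of $K_1$ and $K_2$, respectively.

### 5.1 Vector descriptions

An *$(N,L)$-description* of a code $C\subseteq\mathbb F^n$, where $n\le N$, is a realization of $C\times\{0\}^{N-n}$ with at most $L$ vertices and one external half-edge, in which every half-edge carries a vector in $\mathbb F^N$. Each vertex must be one of the following:

- an equality or zero-sum constraint of degree at most 3;
- the graph $\{(u,Mu)\}$ of an $N\times N$ diagonal or Toeplitz matrix $M$.

Any system of equations among vectors of length at most $N$ that is written with $L$ additions, diagonal matrices and rectangular Toeplitz matrices gives an $(N,O(L))$-description. Indeed, we may copy vectors by equality constraints, and pad vectors and matrices to size $N$, enforcing the padding by diagonal projections. Selecting or shifting an interval of coordinates is a Toeplitz operation.

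Vandermonde matrices on geometric progressions are also available. By Bluestein's identity [20],

$$\gamma^{ij}=\gamma^{\binom i2}\,\gamma^{-\binom{i-j}2}\,\gamma^{\binom{j+1}2}, \tag{3}$$

the matrix $(\gamma^{ij})$ is a Toeplitz matrix multiplied on each side by a diagonal matrix. The same holds for $\eta$.

A binary code $B$ has a *sparse system of size $s$* if $B=\{x: H(x,h)=0\text{ for some }h\}$, where the binary matrix $H$ has at most $s$ rows, $s$ columns and $s$ nonzero entries. Let $B_{\mathbb F}$ denote the $\mathbb F$-span of $B$, which is defined by the same equations over $\mathbb F$.

**Lemma (sparse systems).** If $B$ has a sparse system of size $s$, then $B_{\mathbb F}$ has an $(O(s),O(\log s))$-description.

*Proof:* By introducing copies and partial sums, we may assume that every row and column of $H$ has at most three ones. Pad $H$ to size $N\times N$, where $N=O(s)$ is a power of 2. By König's edge-coloring theorem, $H$ is a sum of three matrices, each a diagonal matrix times a permutation matrix.

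By the Beneš network [21], each permutation is a product of $2\log_2N-1$ permutations, each of which moves every index by $0$ or $\pm2^i$ for a single $i$. Such a permutation is a sum of three products of a diagonal matrix and a shift. ∎

### 5.2 Array descriptions

An *array description of side $k$* is defined in the same way, except that half-edges carry $k\times k$ arrays and each vertex is a *row vertex* or a *column vertex*.

A row vertex imposes a constraint $\Gamma_y$ on row $y$ of its arrays, separately for each $y$. Either all $\Gamma_y$ are the same equality or zero-sum constraint of degree at most 3, or $\Gamma_y$ is the graph of a matrix $M_y$, where the $M_y$ are all diagonal or all Toeplitz. Column vertices are defined symmetrically. The dual of an array description is again an array description.

**Lemma (folding).** Let $C$ have an $(N,L)$-description, and let $k=3\lceil\sqrt N\rceil<2^a$. Then $C$, padded with zero coordinates, has an array description of side $k$ with $O(L)$ vertices.

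*Proof:* Let $\nu=k/3$. Store coordinate $i+\nu j$ of a vector, $0\le i,j<\nu$, at position $i$ of row $j$. Let $\Pi$ be the diagonal projection that clears all unused positions, and impose $(1-\Pi)u=0$ on every array that represents a vector. Equality, zero-sum and diagonal constraints carry over directly.

Consider a Toeplitz matrix $(t_{p-p'})$, with $t_d=0$ for $|d|\ge N$. Define $k\times k$ Toeplitz matrices $T_d=(t_{i-i'+\nu d})_{i,i'}$. If $u_0,\dots,u_{\nu-1}$ are the first rows of the input, then row $j$ of the output is $\sum_{j'}T_{j-j'}u_{j'}$, before applying $\Pi$. For $j<\nu$, this is the coefficient of $Y^{j+\nu-1}$ in $T(Y)u(Y)$, where

$$T(Y)=\sum_{|d|<\nu}T_dY^{d+\nu-1},\qquad u(Y)=\sum_{j<\nu}u_jY^j .$$

The product has degree less than $k$, so we may compute it by evaluation and interpolation:

1. apply $V=(\gamma^{ij})_{0\le i,j<k}$ to every column;
2. multiply row $j$ by the Toeplitz matrix $T(\gamma^j)$;
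3. apply $V^{-1}$ to every column;
4. shift every column by $\nu-1$ places, and apply $\Pi$.

By (3), $V$ takes three vertices. The same vertices, connected in the opposite direction, give $V^{-1}$. ∎

## 6 Construction of robust realizations

We now show that any array description can be made robust, if vertices of degree $O(k)$ are allowed. These vertices will have short descriptions, so that the construction can be repeated.

### 6.1 Encoded realizations

Assume that $8k<2^a$. Let

$$I=\{\gamma^i:0\le i<k\},\qquad I'=\{\gamma^i:k\le i<8k\},$$

and define $J$ and $J'$ similarly from $\eta$. We index arrays by $I\times J$, so that row $y\in J$ is a vector in $\mathbb F^I$.

For $x\in I\cup I'$, let $\lambda_x$ be the square root of $\prod_{x'\ne x}(x-x')^{-1}$, the product being over $I\cup I'$. Define

$$Q_1=\{(\lambda_xf(x))_{x\in I\cup I'}:\deg f<4k\}.$$

By Lagrange interpolation, $\sum_x\lambda_x^2h(x)=0$ whenever $\deg h\le8k-2$. Thus $Q_1$ is self-dual. Define $\mu_y$ and the self-dual code $Q_2$ on $J\cup J'$ in the same way.

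Take an array description of side $k$ with $L$ vertices. By inserting degree-2 equality vertices, we may assume that every edge joins a row vertex to a column vertex, and that the external half-edge is at a row vertex.

We extend the constraints $\Gamma_y$ of a row vertex to constraints $\Gamma(\beta)$ for all $\beta\in\mathbb F$. An equality or zero-sum constraint is left unchanged. Otherwise, let $M(Y)$ be the matrix polynomial of degree less than $k$ with $M(y)=M_y$ for $y\in J$, and let $\Gamma(\beta)$ be the graph of $M(\beta)$. Since $M(\beta)$ is a linear combination of the $M_y$, it is again diagonal or Toeplitz.

The *encoded realization* has the following parts.

- **Row blocks.** Each row vertex becomes $7k$ vertices, called blocks, indexed by $\beta\in J'$. For each half-edge $e$ of the original vertex, block $\beta$ has a port $p_e\in\mathbb F^{I'}$. Its constraint is that there exist $u_e\in\mathbb F^I$ with $(u_e,p_e)\in Q_1$ for all $e$ and $(u_e)_e\in\Gamma(\beta)$.
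- **Column blocks.** Each column vertex becomes $7k$ blocks indexed by $\alpha\in I'$, defined symmetrically using $Q_2$.
- **Bundles.** Each edge becomes a bundle of scalar edges indexed by $I'\times J'$. Edge $(\alpha,\beta)$ joins position $\alpha$ of a port of row block $\beta$ to position $\beta$ of a port of column block $\alpha$.
- **Terminal.** The external symbols form an array indexed by $I\times J$. Each of its $k$ rows is the $I$-part of a vertex with code $Q_1$. The $I'$-parts of these vertices are joined, by edges indexed by $I'\times J$, to the $J$-parts of $7k$ vertices with code $Q_2$, one for each $\alpha\in I'$. The $J'$-parts of the latter form the column side of one more bundle, which leads to the row vertex that had the external half-edge.

**Theorem (encoding).** If the array description realizes $C$, then the encoded realization is a robust realization of $C$. It has $O(Lk)$ vertices, and the code at each vertex has a $(21k,L_0)$-description, where $L_0$ is an absolute constant.

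*Proof:* The number of vertices is clear. Each vertex code has length at most $21k$ and is defined by at most three Reed–Solomon constraints and at most one constraint $\Gamma(\cdot)$. By (3), it has a description of the stated kind.

To prove soundness, consider a configuration with $w$ broken edges. We may assume that $w\le k^2$, since there are only $k^2$ external symbols.

*Bundles.* Divide the values at position $(\alpha,\beta)$ of a bundle $e$ by $\lambda_\alpha\mu_\beta$. On the row side, the rows are then polynomials of degree less than $4k$. On the column side, the columns are. The grid lemma gives a polynomial $P_e$ that agrees with the row side on all but $k$ rows, and with the column side on all but $k$ columns. Call the agreeing rows and columns *good* for $e$. Define the array

$$z_e(x,y)=\lambda_x\mu_yP_e(x,y),\qquad(x,y)\in I\times J .$$

*Vertices.* We claim that the arrays $z_e$ satisfy all constraints of the array description. Consider a row vertex. If $\beta\in J'$ is good for all of its bundles, then in block $\beta$ we have $u_e=\mu_\beta(\lambda_xP_e(x,\beta))_{x\in I}$. Hence

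$$\big((\lambda_xP_e(x,\beta))_{x\in I}\big)_e\in\Gamma(\beta). \tag{4}$$

For an equality or zero-sum constraint, (4) is a system of polynomial equations in $\beta$ of degree less than $4k$, and it holds for at least $7k-3k=4k$ values. For a matrix constraint, the degree is less than $5k$, and it holds for at least $7k-2k=5k$ values. In both cases (4) holds identically. Taking $\beta\in J$ proves the claim for row vertices, and column vertices are symmetric.

Therefore the array $z=z_e$ of the terminal bundle $e$ is a codeword of $C$.

*Terminal.* Suppose that row $y$ of the external array differs from row $y$ of $z$. The word of $Q_1$ at the terminal vertex for this row then differs from the word $(\lambda_x\mu_yP_e(x,y))_{x\in I\cup I'}$ of $Q_1$. So the two words differ in more than $3k$ positions $\alpha\in I'$. More than $2k$ of these positions are good columns for $e$.

For a good column $\alpha$, the vertex with code $Q_2$ has the value $\lambda_\alpha\mu_yP_e(\alpha,y)$ at position $y$. Thus more than $2k$ of the terminal edges $(\alpha,y)$ are broken. It follows that at most $w/2k$ rows differ, and so the external array is within distance $w/2$ of $z$. This proves soundness.

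*The dual.* A row block is realized by a vertex $\Gamma(\beta)$ with a copy of $Q_1$ attached to each port. Since $Q_1$ is self-dual, the duality theorem shows that its dual is the row block built from $\Gamma(\beta)^\perp$. Duality interchanges equality and zero-sum constraints, and takes $\{(u,Mu)\}$ to $\{(M^{\mathsf T}v,v)\}$. Transposition commutes with interpolation. Column blocks behave in the same way, and the terminal is self-dual.

Hence the dual of the encoded realization is the encoded realization of the dual array description. The latter realizes $C^\perp$, so the argument above proves dual soundness. ∎

### 6.2 Recursion

**Theorem (robust realization).** Let $C$ have an $(N,L)$-description, with $N\ge2$ and $2^a>24\lceil\sqrt N\rceil$. Then $C$ has a robust realization with at most $LN(\log 2N)^{O(1)}$ vertices, each of degree at most $2^{14}$.

*Proof:* If $N\le2^{14}$, use a single vertex. Otherwise, apply the folding lemma and the encoding theorem with $k=3\lceil\sqrt N\rceil$. We obtain a robust realization of a padded version of $C$ with at most $cL\sqrt N$ vertices, for an absolute constant $c$. Each vertex has an $(N',L_0)$-description, where

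$$N'=21k\le64\sqrt N\le N/2 .$$

Realize these vertex codes recursively, over the same field. Substitute the results and delete the padding. By the substitution lemma, the result is robust.

Since $N'/2^{12}\le(N/2^{12})^{1/2}$, there are at most $\log_2\log_2N+O(1)$ levels. If $v(N,L)$ is the largest number of vertices produced, then

$$\frac{v(N,L)}N\le64cL\,\frac{v(N',L_0)}{N'} .$$

Every level after the first thus contributes a constant factor, which gives the bound. ∎

Combining this theorem with the sparse system lemma, we obtain:

**Corollary (sparse codes).** If a binary code $B$ has a sparse system of size $s$, then, for a field $\mathbb F$ of degree $\ell=O(\log^2s)$, the code $B_{\mathbb F}$ has a robust realization with $s\,\mathrm{polylog}\,s$ vertices of bounded degree. ∎

## 7 Fault-tolerant protocols

For a linear code $B$, write $|B\rangle=\sum_{b\in B}|b\rangle$. We first reduce general stabilizer states to states of this form, and then build the protocol.

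### 7.1 Removing the phases

The next lemma moves all phases into single-qubit measurements, and protects those measurements by a punctured self-dual code. Puncturing is used similarly in magic state distillation [22].

**Lemma (phases).** Let the $n$-qubit state $\psi$ have a Clifford description of size $s$. Then there are a binary code $B$ of length $n+m$, with a sparse system of size $s\,\mathrm{polylog}\,s$, and a product $\langle o|$ of $\mathsf Y$ eigenstates on the last $m$ qubits, such that

$$\langle o|B\rangle=\psi,\qquad\langle o|\mathsf Z^e|B\rangle=0\quad\text{for all }e\in\mathbb F_2^m\text{ with }0<|e|\le n .$$

*Proof:* Expand the description as a sum over binary values on its wires. Preparations, projections and CNOT gates impose linear constraints. A phase gate on a wire with value $z$ contributes $i^z$. A Hadamard gate with input $z$ and output $z'$ contributes $(-1)^{zz'}=i^{\,z+z'+3(z\oplus z')}$.

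List all the bits that occur in these exponents, with multiplicity, as a vector $y\in\mathbb F_2^r$, where $r=O(s)$. The fibers of a linear map have equal size, so

$$\psi=\sum_{(x,y)\in B_0}i^{|y|}|x\rangle$$

for a code $B_0$ with a sparse system of size $O(s)$.

Next we need a binary self-dual code $G$ with minimum distance greater than $r+n$. Let $q$ be the least power of 2 with $q\ge2(r+n)$. The evaluations on $\mathbb F_q$ of the polynomials of degree less than $q/2$ form a self-dual code of distance $q/2+1$. Expand it in a trace-orthonormal basis of $\mathbb F_q$, which exists in characteristic 2 [23], and call the result $G$. The additive fast Fourier transform [24] encodes $G$ with $q\,\mathrm{polylog}\,q$ XOR gates, so $G$ has a sparse system of that size.

Write the words of $G$ as $(y,y')\in\mathbb F_2^r\times\mathbb F_2^m$. No nonzero word of $G=G^\perp$ has $y'=0$. Hence $y'$ determines $y$, and every $y$ occurs.

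Since $G$ is self-orthogonal, half the weight is a linear function on $G$ modulo 2. It therefore equals $v\cdot y'$ for some $v$, and on $G$ we have $i^{|y|}=(-1)^{v\cdot y'}i^{-|y'|}$. Define

$$\langle o|=\sum_{y'}(-1)^{v\cdot y'}i^{-|y'|}\langle y'|,\qquad B=\{(x,y'):(x,y)\in B_0,\ (y,y')\in G\text{ for some }y\}.$$

Then $\langle o|$ is a product of $\mathsf Y$ eigenstates, and

$$\langle o|\mathsf Z^e|B\rangle=\sum_{(x,y)\in B_0}i^{|y|}|x\rangle\sum_{y':(y,y')\in G}(-1)^{e\cdot y'} .$$

The inner sum runs over a coset of $G_0=\{y':(0,y')\in G\}$. For $e=0$ it equals $|G_0|$. In general it vanishes unless $e\in G_0^\perp$, that is, unless $(u,e)\in G^\perp=G$ for some $u$. If $0<|e|\le n$, this would be a nonzero word of weight at most $r+n$, which is impossible. ∎

### 7.2 Edge errors

Fix a basis of $\mathbb F$ over $\mathbb F_2$, so that a symbol is stored in $\ell$ qubits. The Pauli operators on a symbol are then products of shifts $z\mapsto z+\delta$ and characters $(-1)^{\mathrm{Tr}(\zeta z)}$, where $\delta,\zeta\in\mathbb F$.

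Given a realization of $C$, take the state $\bigotimes_v|C_v\rangle$ and project the two halves of each edge onto $\sum_z\langle z,z|$. This *contraction* yields $|C\rangle$.

**Lemma (edge errors).** Let the realization be robust, and let Pauli errors act on $t$ edges before contraction. Then the result is either zero, or $|C\rangle$ with a Pauli error on at most $2t$ symbols.

*Proof:* We may move the error on each edge to one of its halves. The contraction then equals

$$\sum_c(-1)^{\mathrm{Tr}(\zeta\cdot c)}\,|\mathrm{ext}(c)\rangle .$$

Here $\mathrm{ext}(c)$ is the external part of $c$, and the sum is over the configurations whose differences across the edges form a prescribed vector $\delta$. Both $\delta$ and $\zeta$ are supported on at most $t$ edges. Suppose that the sum is nonzero.

The configurations in the sum form a coset $c_0+(\mathcal U\cap\mathcal V)$. By soundness, $\mathrm{ext}(c_0)\in x_0+C$ for some $x_0$ of weight at most $t$.

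Since the sum is nonzero, $\mathrm{Tr}(\zeta\cdot c)=0$ for every $c\in\mathcal U\cap\mathcal V$ with $\mathrm{ext}(c)=0$. These $c$ form a vector space over $\mathbb F$, so in fact $\zeta\cdot c=0$ for all of them. Hence there is a vector $u$ such that $\zeta\cdot c=u\cdot\mathrm{ext}(c)$ on $\mathcal U\cap\mathcal V$.

The assignment with external part $u$ and internal part $\zeta$ is thus orthogonal to $\mathcal U\cap\mathcal V$. By (1), it differs from a configuration of the dual realization by an element of $\mathcal V^\perp$. That configuration has external part $u$ and at most $t$ broken edges. By dual soundness, $u\in u_0+C^\perp$ for some $u_0$ of weight at most $t$.

The contraction is therefore $|C\rangle$ acted on by the character $u_0$ and the shift $x_0$. ∎

To remove the factor 2, we will encode each internal qubit by the isometry

$$W|0\rangle=|0000\rangle+|1111\rangle,\qquad W|1\rangle=|0011\rangle+|1100\rangle .$$

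Take two qubits encoded by $W$, and project each of the four pairs of corresponding physical qubits onto $\langle00|+\langle11|$. Any Pauli error may be moved to one side, where it becomes an operator $E$. Its effect is that of $W^{\mathsf T}EW$ on the unencoded contraction. This operator is always zero or a Pauli operator. It is zero when $E$ has weight 1, since then $E$ anticommutes with one of the stabilizers $\mathsf X^{\otimes4}$, $\mathsf Z_1\mathsf Z_2$, $\mathsf Z_3\mathsf Z_4$.

### 7.3 The main theorem

**Theorem (fault-tolerant preparation).** Every state $\psi$ with a Clifford description of size $s$ has a fault-tolerant protocol of size $s\,\mathrm{polylog}\,s$ and depth $\mathrm{polylog}\,s$.

*Proof:* Let $B$ and $\langle o|$ be as in the phase lemma, and take the robust realization of $B_{\mathbb F}$ from the sparse code corollary. In the chosen basis, $|B_{\mathbb F}\rangle=|B\rangle^{\otimes\ell}$, and each symbol contains one qubit of each copy. The protocol is as follows.

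1. For every vertex $v$, prepare $|C_v\rangle$ with all qubits of its internal half-edges encoded by $W$. This is a stabilizer state on $O(\ell)$ qubits. Use the small state lemma, for all vertices in parallel.
2. On every edge, measure corresponding pairs of physical qubits in the Bell basis.
3. Measure in the $\mathsf Y$ basis the last $m$ external qubits of the first copy.
4. Apply the test and correction of the measurement lemma, taking for $\langle o_0|$ the product of $\langle o|$ and the vectors $\langle00|+\langle11|$. Output the first $n$ qubits of the first copy.

Let $\Omega$ be the ideal state after step 1. Then $\langle o_0|\Omega\rangle=\psi\otimes|B\rangle^{\otimes(\ell-1)}$. So the measurement lemma applies, and without faults the protocol accepts. The size and depth bounds hold because $\ell$ is polylogarithmic in $s$.

Suppose that the protocol accepts with $w$ faults. The faults in step 1 leave at most one qubit error each. A later fault is equivalent to a Pauli error, just after step 1, on one Bell pair or one external qubit. By the measurement lemma, the final state is therefore $\langle o_0|E\Omega\rangle\ne0$, where $E$ acts on $w_1$ Bell pairs and $w_2$ external qubits, and $w_1+w_2\le w$.

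Because of the encoding by $W$, an edge can carry a nontrivial error only if at least two of its Bell pairs are affected. At most $w_1/2$ edges do so. By the edge error lemma, contraction gives $|B\rangle^{\otimes\ell}$ with a Pauli error whose weight on the first copy is at most $w_1+w_2\le w$.

If $w\le n$, then the part of this error on the last $m$ qubits acts on $\langle o|$ as some $\mathsf Z^e$ with $|e|\le n$. The final state is nonzero, so $e=0$ by the phase lemma. The output is thus $\psi$ with an error of weight at most $w$.

If $w>n$, then the output is a Pauli image of $\psi$ by part (c) of the measurement lemma, and every Pauli operator on the output has weight at most $n$. ∎

**Remarks.** Fixing the outcomes of any protocol gives a Clifford description of comparable size. The theorem is therefore optimal up to the polylogarithmic factor, for every state individually.

Since descriptions may use projections, the theorem applies to $|B\rangle$ and $|B^\perp\rangle$ for every low-density parity-check code $B$ of length $n$, with $s=O(n)$. In particular, the all-zero and all-plus logical states of every CSS LDPC code have fault-tolerant protocols of size $n\,\mathrm{polylog}\,n$, whatever the distance.

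### 7.4 Encoders and error correction

**Corollary (Clifford isometries).** Let $V$ be an isometry given by a Clifford circuit of size $s$ with ancillas in state $|0\rangle$. There is a protocol of size $s\,\mathrm{polylog}\,s$ and depth $\mathrm{polylog}\,s$ that always accepts without faults and that, whenever it accepts with $w$ faults, implements $E_{\rm out}VE_{\rm in}$ for Pauli operators of total weight at most $w$.

*Proof:* Prepare the state $\sum_x|x\rangle\otimes V|x\rangle$ fault-tolerantly. Measure each input qubit together with the corresponding qubit of the first register in the Bell basis. Since $V$ is Clifford, the Pauli operator produced by teleportation can be undone by a Pauli operator on the output, controlled linearly by the outcomes. An error on a qubit of the first register, or a fault in its Bell measurement, is equivalent to an error on one input qubit. ∎

Theorem 2 of [6] gives explicit asymptotically good qubit codes, of any rate in $(0,1)$, whose encoders consist of $O(n)$ CNOT gates acting on the message and on qubits in states $|0\rangle$ and $|+\rangle$. Hence:

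**Corollary (good codes).** For every rate in $(0,1)$, there are asymptotically good quantum codes with fault-tolerant encoders of size $n\,\mathrm{polylog}\,n$ and depth $\mathrm{polylog}\,n$. ∎

Finally, detection may be traded for correction in the usual way.

**Corollary (no rejection).** If the final Pauli correction may be an arbitrary function of the outcomes, then the preparation protocol need never reject, and $w$ faults leave an error of weight at most $2w$.

*Proof:* Propagate a pattern of faults through the protocol. It changes the values of the acceptance checks by a syndrome and multiplies the output by a Pauli operator. Both depend additively on the pattern, since all controls are affine.

Given the observed syndrome, choose a smallest pattern with that syndrome, and undo its Pauli operator. The sum of the true and chosen patterns has at most $2w$ faults and passes all checks. By the main theorem, its effect on $\psi$ is an error of weight at most $2w$. ∎

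## 8 Conclusion

Making a stabilizer circuit fault-tolerant against an arbitrary number of worst-case faults costs only a polylogarithmic factor in size. The proof rests on one operation on normal realizations, which reduces vertex degrees to their square roots, loses nothing in soundness, and commutes with duality.

Several questions remain. We have not optimized the exponent of the logarithm or the constants, which are large, and we do not know whether any unbounded overhead is necessary. In particular, fault-tolerant encoders of linear size for good codes are not obtained here.

Our acceptance tests and corrections are parities, but the decoder in the version without rejection is a minimum-weight search. An efficient replacement would be desirable. Finally, we have considered only worst-case faults and unrestricted connectivity, and have made no claim about thresholds under stochastic noise.
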